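# Contractible stability spaces for Kleinian singularities and 2‑Calabi–Yau quiver categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of stability conditions on the minimal resolution of any Kleinian singularity, with supports on the exceptional fibre, is contractible. For the 2‑Calabi–Yau category of any connected non‑Dynkin graph, we prove that the Artin group acts faithfully, classify spherical objects and finite length hearts, and show that the distinguished component of the stability space is contractible. The argument works for arbitrary Coxeter labels. It therefore also proves the K(π,1) conjecture and solves the word problem for all finitely generated Artin groups.

## 1. Introduction

Kawatani's paper [Ka] is motivated by the hypothesis that nonempty spaces of stability conditions are contractible. He traces it to the category $D^b_Z(X)$ of complexes on the minimal resolution $X$ of a Kleinian singularity, supported on the exceptional fibre $Z$. Its stability space is expected to be the universal cover of an aspherical configuration space.

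The hypothesis is now known to fail for general categories. Components can be non‑contractible [CHQY], and the stability space of a smooth projective variety can be disconnected [No, OY]. We prove it in the setting where it originated.

### Results

Let $Q$ be a finite connected graph without loops that is not of Dynkin type. Multiple edges are allowed. Let $\mathcal D_Q$ be the derived category of complexes over its complex preprojective algebra with finite‑dimensional nilpotent total cohomology. Let $\mathrm{Stab}^\circ(\mathcal D_Q)$ be the component containing the stability conditions with the standard heart. For $Q$ of affine ADE type, $\mathcal D_Q\simeq D^b_Z(X)$ [KV].

**Theorem A.**
1. For every complex Kleinian singularity, the whole space of locally finite stability conditions on $D^b_Z(X)$ is contractible.
2. For every $Q$ as above, $\mathrm{Stab}^\circ(\mathcal D_Q)$ is contractible and is preserved by every autoequivalence.

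More generally, let $\mathcal D$ be an enhanced 2‑Calabi–Yau category generated by finitely many spherical objects $S_i$, where $\mathrm{Hom}^*(S_i,S_j)$ is concentrated in degree 1 for $i\ne j$. Join $i$ and $j$ by $\dim\mathrm{Hom}^1(S_i,S_j)$ edges. Let $G$ be the Artin group with label $2$, $3$ or $\infty$ according as this number is $0$, $1$ or at least $2$. It acts by spherical twists [ST].

**Theorem B.** Suppose this graph is connected and not Dynkin.
1. The group $G\times\mathbb Z$, with $\mathbb Z$ acting by shifts, acts simply transitively on the finite length hearts of bounded t‑structures on $\mathcal D$. In particular, $G$ acts faithfully.
2. Every spherical object of $\mathcal D$ has the form $gS_i[n]$ with $g\in G$.

For example, this applies to the sheaves $\mathcal O_{C_i}(-1)$ for any finite connected non‑Dynkin configuration of $(-2)$‑curves on a projective K3 surface.

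**Theorem C.** Every finitely generated Artin group satisfies the K(π,1) conjecture and has solvable word problem.

### Previous work and what is new

- Bridgeland [Br] in finite and affine type, and Ikeda [Ik] in general, described $\mathrm{Stab}^\circ$ as a covering space.
- Faithfulness was proved in type $A$ by Khovanov–Seidel and Seidel–Thomas [KS, ST], and in finite ADE type by Brav–Thomas [BT].
- In finite ADE type, spherical objects and hearts were classified in [BDL, HW].
- For $A_n$ singularities, Ishii–Uehara [IU] classified spherical objects. Ishii–Ueda–Uehara [IUU] proved that the stability space is connected and simply connected.
- For $D$ and $E$ singularities, Paolini–Salvetti [PS] reduced contractibility of $\mathrm{Stab}^\circ$ to simple connectedness. This is the state of the problem recorded in [CHQY, §1.2].
- The K(π,1) conjecture was proved in spherical type [De], FC type and dimension two [CD], affine type [PS], and dimension three [HP]. It is also known when all irreducible spherical parabolics have type $A$, $B$ or $I_2$ [TT].

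To my knowledge, Theorem A(1) is new in types $D$ and $E$, and Theorems A(2) and B are new for general graphs. I do not prove connectedness of the whole stability space for wild $Q$, and I do not treat Kawatani's comparison problem for morphism categories.

### Method and credit

We filter the Deligne complex by a height, obtained by harmonically extending the dimension vector of the lowest cohomology of a test object. Proposition 4.4 shows that the lower part of each descending link is empty or contractible. Proposition 5.2 shows that the height has no unexpected local minima.

I recall the idea of such "harmonic heights" for a categorical braid action from a 2026 announcement, attributed to OpenAI, of a proof of the K(π,1) conjecture. I have not been able to consult that text or confirm what it proves. Nothing below relies on it, but I claim no priority for that idea or for Theorem C.

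Lemma 3.2 is a derived form of familiar properties of reflection functors; compare [BKT]. Reducing the cohomological width of an object by twists goes back to [IU, BDL, HW]. The categories used for general labels are those of Heng–Licata [HL].

## 2. The setting

### 2.1. Coxeter and Artin groups

Fix a Coxeter matrix $(m_{ij})$ on a finite set $V$, with connected Coxeter graph and infinite Coxeter group $W=\langle s_i\rangle$. Let $G=\langle t_i\rangle$ be the Artin group and $G^+$ the submonoid generated by the $t_i$. Write $\tilde w\in G^+$ for the lift of a reduced word for $w\in W$. For $I\subset V$ we have subgroups $W_I$, $G_I$ and a submonoid $G_I^+$. Call $I$ *spherical* if $W_I$ is finite.

Give $\mathbb R^V$, with basis $\alpha_i$, a symmetric form with $(\alpha_i,\alpha_i)=2$ and $(\alpha_i,\alpha_j)=-\gamma_{ij}$. Here $\gamma_{ij}=2\cos(\pi/m_{ij})$ if $m_{ij}<\infty$, and $\gamma_{ij}\ge2$ otherwise. The group $W$ acts by $s_iv=v-(\alpha_i,v)\alpha_i$. The vector $w\alpha_i$ is nonnegative if $\ell(ws_i)>\ell(w)$ and nonpositive otherwise. A functional is *dominant* if it is nonnegative on the $\alpha_i$.

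Write $C_I$ for the Gram matrix of $I$. We use three standard facts.

- **(F1)** $I$ is spherical if and only if $C_I$ is positive definite. In that case $C_I^{-1}$ has nonnegative entries.
- **(F2)** Suppose $I$ is connected and some $z\ge0$ satisfies $C_Iz\ge0$ and $C_Iz\ne0$. Then $I$ is spherical. To see this, pair $C_Iz$ with the positive eigenvector for the least eigenvalue of $C_I$.
- **(F3)** A spherical Artin monoid has least common multiples for the prefix order. Every element of its group has the form $p^{-1}p'$ with $p,p'$ positive [BS, De].

A *spherical coset* is a coset $G_Ig$ with $I$ spherical. These form a poset $\mathcal P$ under inclusion, whose order complex is the Deligne complex. It is connected, because the $t_i$ generate $G$.

We identify posets with their order complexes. An order preserving self‑map $f$ with $f(x)\le x$ for all $x$, or with $f(x)\ge x$ for all $x$, is homotopic to the identity.

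### 2.2. Categories

Let $k$ be algebraically closed. Let $\mathcal D$ be a dg‑enhanced $k$‑linear triangulated category with finite‑dimensional total Hom spaces and Serre duality $\mathrm{Hom}^n(E,F)\cong\mathrm{Hom}^{2-n}(F,E)^*$. Write $E\perp F$ if $\mathrm{Hom}^*(E,F)=0$. This relation is symmetric.

Assume that $\mathcal D$ is generated as a triangulated category by spherical objects $S_{i\omega}$, where $i\in V$ and $\omega$ lies in a finite set $\Omega$. Assume that morphisms between distinct generators lie in degree 1, and vanish when the generators have the same *colour* $i$. Their extension closure $\mathcal A$ is then the heart of a bounded t‑structure. It has finite length, and its simple objects are the $S_{i\omega}$ (see [Al]).

Put $S_i=\bigoplus_\omega S_{i\omega}$ and $S=\bigoplus_iS_i$. Let $\mathcal A_I$ be the Serre subcategory generated by the colours in $I$. Let $T_i$ be the product of the commuting twists in the $S_{i\omega}$. Then $T_iS_{i\omega}=S_{i\omega}[-1]$, and there are triangles

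$$\Lambda_iE\to E\to T_iE,\qquad \Lambda_iE[1]\to T_i^{-1}E\to E,\qquad \Lambda_iE=\bigoplus_{\omega,n}\mathrm{Hom}^n(S_{i\omega},E)\otimes S_{i\omega}[-n].\tag{2.1}$$

The second is obtained by applying $T_i^{-1}$ to the first.

We make three further assumptions. Here $\mathrm{add}\,E$ denotes the summands of finite sums of copies of $E$.

- **(H1)** The $T_i$ satisfy the braid relations. Thus $t_i\mapsto T_i$ defines an action of $G$ on isomorphism classes of objects.
- **(H2)** There are weights $d_\omega>0$ with $\sum_\omega d_\omega\dim\mathrm{Hom}^1(S_{i\omega},S_{j\omega'})=\gamma_{ij}d_{\omega'}$ for $i\neq j$.
- **(H3)** There are exact endofunctors $\Phi_x$ for $x\in\Omega$, one of them the identity, such that $\Phi_xT_iE\cong T_i\Phi_xE$ for all $E$, $\Phi_xS_{i\omega}\in\mathrm{add}\,S_i$, and
$$\sum_xd_x[\Phi_xS_{i\omega}]=d_\omega\sum_{\omega'}d_{\omega'}[S_{i\omega'}].$$

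**The plain case** is the one in which $\Omega$ is a point, $d=1$, $\Phi=\mathrm{id}$ and $\gamma_{ij}=\dim\mathrm{Hom}^1(S_i,S_j)$. Then (H1) holds by [ST], and (H2) and (H3) are trivial. Only this case is needed for Theorems A and B.

Define $\underline{\dim}:K_0(\mathcal D)\to\mathbb R^V$ by $\underline{\dim}\,S_{i\omega}=d_\omega\alpha_i$. For a functional $\theta$, abbreviate $\theta(\underline{\dim}\,E)$ to $\theta(E)$. Checking on simple objects gives

$$\sum_\omega d_\omega\chi(S_{i\omega},F)=(\alpha_i,\underline{\dim}\,F),\qquad\sum_xd_x\chi(\Phi_xE,F)=(\underline{\dim}\,E,\underline{\dim}\,F).\tag{2.2}$$

In particular $\underline{\dim}\,T_iF=s_i\,\underline{\dim}\,F$.

Call $E$ *symmetric* if $\Phi_xE\in\mathrm{add}\,E$ for all $x$. The object $S$ is symmetric, and in the plain case every object is. The $\Phi_x$ are t‑exact, so symmetry is preserved by $G$, by truncation and by taking cohomology.

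By (H3), every $S_{i\omega'}$ is a summand of some $\Phi_xS_{i\omega}$. Applying the exact functors $\Phi_x$ therefore gives the following.

**(Sym)** Let $A\in\mathcal A$ be symmetric. If one simple of colour $i$ embeds in $A$, then all of them do. If one is a composition factor of the largest quotient of $A$ in $\mathcal A_I$, then all of them are.

### 2.3. A category for every Coxeter matrix

This construction follows [HL] and is used only for Theorem C. Take $k=\mathbb C$.

For each finite label $m\ge4$ that occurs, take the $SU(2)$ fusion category of level $m-2$. It has simple objects $X_0,\dots,X_{m-2}$, with $X_1\otimes X_a=X_{a-1}\oplus X_{a+1}$ and $\mathrm{FPdim}\,X_1=2\cos(\pi/m)$. Let $\mathcal C$ be the Deligne product of these spherical fusion categories. Let $\Omega$ be its set of simple objects, and put $d=\mathrm{FPdim}$.

Order $V$. For $i<j$, let $X_{ij}$ be $0$, $\mathbf 1$ or $\mathbf 1^{\oplus2}$ if $m_{ij}$ is $2$, $3$ or $\infty$ respectively. Otherwise let it be $X_1$ from the factor for $m_{ij}$. Put $X_{ji}=X_{ij}^*$.

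Form the graded algebra $\mathsf Z=\bigoplus \mathsf Z_{ij}$ in $\mathcal C$, with $\mathsf Z_{ii}=\mathbf 1\oplus\mathbf 1[-2]$ and $\mathsf Z_{ij}=X_{ij}[-1]$. Its only nonzero products in positive degree are the evaluation maps $\mathsf Z_{ij}\otimes \mathsf Z_{ji}\to\mathbf 1[-2]$, taken with sign $+$ if $i<j$ and $-$ if $i>j$.

Let $\mathcal D$ be the category of finite twisted complexes of the right modules $S_{i\omega}=\omega\otimes e_i\mathsf Z$. Then $\mathrm{Hom}^*(S_{i\omega},S_{j\omega'})=\mathrm{Hom}_{\mathcal C}(\omega,\omega'\otimes \mathsf Z_{ji})$. The spherical trace gives a perfect graded‑symmetric pairing of degree 2 on these spaces, and hence Serre duality on $\mathcal D$.

Put $\Phi_x=x\otimes-$. It commutes with $T_i$, since $T_iE$ is the cone of $Ee_i\otimes e_i\mathsf Z\to E$. The identities in (H2) and (H3) are the standard ones for Frobenius–Perron dimensions.

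If $3\le m=m_{ij}<\infty$, the generators of colours $i$ and $j$ form a disjoint union of $A_{m-1}$‑configurations, coloured alternately. In the Artin group of type $A_{m-1}$, the products over the two colour classes satisfy the braid relation of length $m$, because both sides equal the Garside element [BS]. If $m_{ij}=2$, the twists commute. Thus (H1) holds.

## 3. Twists and the lowest cohomology

By (2.1), the maps $H^n(E)\to H^n(T_iE)$ have kernel and cokernel in $\mathrm{add}\,S_i$. We use this throughout.

**Lemma 3.1.**
1. $T_i$ preserves $\mathcal D^{\ge0}$, and $T_i^{-1}$ preserves $\mathcal D^{\le0}$.
2. For $E\in\mathcal D^{\ge0}$, we have $T_i^{-1}E\in\mathcal D^{\ge0}$ if and only if $\mathrm{Hom}(S_i,H^0E)=0$.
3. If $E\in\mathcal D^{\le m}$, then $T_iE\in\mathcal D^{\le m+1}$. If also $\mathrm{Hom}(H^mE,S_i)=0$, then $T_iE\in\mathcal D^{\le m}$.

*Proof.* (1) For $E\in\mathcal D^{\ge0}$ we have $\Lambda_iE\in\mathcal D^{\ge0}$, and the evaluation map $H^0\Lambda_iE\to H^0E$ is injective. So $T_iE\in\mathcal D^{\geq 0}$. The second claim follows by adjunction.

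(2) If the Hom space vanishes, then $\Lambda_iE[1]\in\mathcal D^{\ge0}$, and (2.1) applies. For the converse, note that $\mathrm{Hom}(S_i,E)=\mathrm{Hom}(S_i[1],T_i^{-1}E)$.

(3) By duality, $\mathrm{Hom}^n(S_i,E)$ vanishes for $n>m+2$, and is dual to $\mathrm{Hom}(H^mE,S_i)$ for $n=m+2$. Now use (2.1). ∎

For $E\in\mathcal D^{\ge0}$ and a functional $\theta$ on $\mathbb R^V$, put

$$f_E(\theta)=\max\{\theta(U):U\subset H^0E\}.$$

This function is convex in $\theta$. It equals $\theta(H^0E)$ when $\theta$ is dominant.

**Lemma 3.2.** Let $E\in\mathcal D^{\ge0}$ and $\theta(\alpha_i)\le0$.
1. $f_{T_iE}(s_i\theta)=f_E(\theta)$.
2. If $\mathrm{Hom}(S_i,H^0E)=0$, then $f_E(s_i\theta)\le f_E(\theta)$.

*Proof.* Subobjects of $H^0E$ correspond to maps $U\to E$ with $U\in\mathcal A$ and with cone in $\mathcal D^{\ge0}$.

(1) Choose $U\subset H^0E$ of least length among the subobjects maximizing $\theta$. Then $\mathrm{Hom}(U,S_i)=0$. By Lemma 3.1, $T_iU\in\mathcal A$ and the cone of $T_iU\to T_iE$ lies in $\mathcal D^{\ge0}$. Since $(s_i\theta)(T_iU)=\theta(U)$, this proves $\ge$.

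Conversely, choose $U\subset H^0T_iE$ of greatest length among the subobjects maximizing $s_i\theta$. Since $(s_i\theta)(\alpha_i)\ge0$, we have $\mathrm{Hom}(S_i,H^0T_iE/U)=0$. Also $\mathrm{Hom}(S_i,U)=0$, by Lemma 3.1(2) applied to $T_iE$. Hence $T_i^{-1}U\in\mathcal A$, and the cone of $T_i^{-1}U\to E$ lies in $\mathcal D^{\ge0}$. This proves $\le$.

(2) Let $U\subset H^0E$ and $n_\omega=\chi(S_{i\omega},U)$. Since $\mathrm{Hom}(S_i,U)=0$, duality gives $n_\omega\le\dim\mathrm{Hom}(U,S_{i\omega})$. So $U$ surjects onto $\bigoplus_\omega S_{i\omega}^{\oplus\max(n_\omega,0)}$. By (2.2), the kernel $U'$ satisfies

$$\theta(U')\ge\theta(U)-\theta(\alpha_i)\sum_\omega d_\omega n_\omega=(s_i\theta)(U).\qquad∎$$

If $w\theta$ is dominant and $\ell(ws_i)<\ell(w)$, then $\theta(\alpha_i)\le0$. Induction on $\ell(w)$ therefore gives

$$f_E(\theta)=(w\theta)(H^0(\tilde wE))\quad\text{whenever $w\theta$ is dominant.}\tag{3.1}$$

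**Lemma 3.3.** Let $J\subset V$ and $E\in\mathcal D^{\ge0}$. If $T_i^{-1}E\in\mathcal D^{\ge0}$ for all $i\in J$, then $\tilde w^{-1}E\in\mathcal D^{\ge0}$ for all $w\in W_J$.

*Proof.* We first show that $M=\tilde wS_i$ lies in $\mathcal A$ whenever $\ell(ws_i)>\ell(w)$. By induction on $\ell(w)$ and Lemma 3.1, $M\in\mathcal D^{[0,1]}$. Let $\rho$ be the sum of the coordinates, and let $\theta=w^{-1}\rho$. Then $\theta(\alpha_i)>0$, so (3.1) gives

$$\rho(H^0M)=f_{S_i}(\theta)=\theta(S_i)=\rho(M).$$

Hence $H^1M=0$.

Now suppose that $w\in W_J$, $i\in J$, $\ell(ws_i)>\ell(w)$ and $\tilde w^{-1}E\in\mathcal D^{\ge0}$. Then $\tilde wS_i\in\mathcal A_J$, so $\mathrm{Hom}(S_i,\tilde w^{-1}E)=\mathrm{Hom}(\tilde wS_i,E)=0$. Lemma 3.1(2) gives the assertion for $ws_i$. ∎

## 4. Heights and descending links

Fix any object $E$. Put

$$\mathsf X=\{g\in G:gE\in\mathcal D^{\ge0}\},\qquad A_g=H^0(gE),\qquad v(g)=\underline{\dim}\,A_g.$$

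By Lemma 3.1, $G^+\mathsf X=\mathsf X$. Let $\mathcal P(\mathsf X)$ be the poset of spherical cosets meeting $\mathsf X$.

**Lemma 4.1.** Let $c$ be a coset of $G_I$ with $I$ spherical, and let $g,g'\in c\cap\mathsf X$. Then $g,g'\in G_I^+z$ for some $z\in c\cap\mathsf X$.

*Proof.* Work with the Artin monoid of $I$, and write $\vee$ for least common multiple. For $y\in\mathsf X$, the set $\Sigma_y=\{p:p^{-1}y\in\mathsf X\}$ is closed under prefixes. We show that $p,p'\in\Sigma_y$ implies $p\vee p'\in\Sigma_y$. The proof is by induction on the length of $p\vee p'$, for all $y$ at once.

We may assume that $p$ begins with $t_i$ and $p'$ with $t_j$. By Lemma 3.3, $q=t_i\vee t_j\in\Sigma_y$. Both $p$ and $q$ begin with $t_i$, so induction at $t_i^{-1}y$ gives $p\vee q\in\Sigma_y$. Both $p\vee q$ and $p'$ begin with $t_j$, so induction at $t_j^{-1}y$ gives $p\vee p'=(p\vee q)\vee p'\in\Sigma_y$.

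Finally, use (F3) to write $y=pg=p'g'$, and take $z=(p\vee p')^{-1}y$. ∎

For spherical $I$, let $\pi_Iv$ be the unique vector that agrees with $v$ outside $I$ and is orthogonal to $\alpha_i$ for all $i\in I$. By (F1), it depends linearly, with nonnegative coefficients, on the coordinates of $v$ outside $I$.

For $c=G_Ig$ with $g\in\mathsf X$, define

$$a(c)=\pi_Iv(g)\ge0,\qquad h(c)=\sum_{i\in V}a(c)_i.$$

These do not depend on the choice of $g$. The *height* $h$ takes finitely many values below any bound.

We need two comparison formulas. First let $J\supset I$ be spherical. The vector $a(c)-a(G_Jg)$ is supported on $J$ and has the same pairings with the $\alpha_i$, $i\in J$, as $a(c)$ does. By (F1),

$$h(c)-h(G_Jg)=\sum_{i\in J\setminus I}\lambda_i\,(\alpha_i,a(c))\quad\text{with all }\lambda_i>0.\tag{4.1}$$

Next let $J\subset I$, and put $e_i(g)=v(g)_i-a(c)_i$. Then $a(G_Jg)-a(c)=\pi_J(v(g)-a(c))$, so

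$$h(G_Jg)-h(c)=\sum_{i\in I\setminus J}\mu_i\,e_i(g)\quad\text{with all }\mu_i>0.\tag{4.2}$$

Build $\mathcal P(\mathsf X)$ by adding cosets in increasing lexicographic order of $(h(c),-|I|)$. Distinct cosets with the same value are incomparable. So each step cones off the *descending link* of $c$, as in [BB]. This link is the join $L(c)*U(c)$, where

$$L(c)=\{c'\in\mathcal P(\mathsf X):c'\subsetneq c,\ h(c')<h(c)\},$$
$$U(c)=\{c'\in\mathcal P(\mathsf X):c'\supsetneq c,\ h(c')\le h(c)\}.$$

Put $V_+(c)=\{i:(\alpha_i,a(c))>0\}$ and $V_{\ge}(c)=\{i:(\alpha_i,a(c))\ge0\}$.

**Lemma 4.2.** If $J\subset V_\ge(c)$ is spherical, then so is $J\cup V_+(c)$. If $V_+(c)\ne\emptyset$, then $U(c)$ is contractible and contains a coset of strictly smaller height than $c$.

*Proof.* Let $K$ be a component of $J\cup V_+(c)$ that meets $V_+(c)$. Since $a(c)\ge0$, the vector $C_K(a(c)|_K)$ is nonnegative and nonzero. So $K$ is spherical by (F2). The other components lie in $J$.

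Identify the cosets in $U(c)$ with their index sets $J\supsetneq I$. By (4.1), the map $J\mapsto J\cap V_\ge(c)$ retracts $U(c)$ onto the poset of all spherical $J$ with $I\subsetneq J\subset V_\ge(c)$. This poset is contracted by

$$J\ \subset\ J\cup V_+(c)\ \supset\ I\cup V_+(c).$$

The last of these cosets has smaller height than $c$, again by (4.1). ∎

To study $L(c)$, identify functionals $u$ on $\mathbb R^I$ with functionals on $\mathbb R^V$ that vanish on $(\mathbb R^I)^\perp$. For such $u$, dominance refers only to $i\in I$.

Call $A'\subset A_g$ *large* if $A_g/A'\in\mathcal A_I$. For $g\in c\cap\mathsf X$ put

$$F_g(u)=\max\{u(A'):A'\subset A_g\text{ large}\}.$$

Let $\theta_0$ be the sum of the coordinates outside $I$. It is $W_I$‑invariant, and $\theta_0(A_g)$ is constant on $c\cap\mathsf X$. For $M\gg0$ we have

$$F_g(u)=f_{gE}(u+M\theta_0)-M\theta_0(A_g).$$

Hence Lemma 3.2 and (3.1) hold for $F$, with $i\in I$ and $w\in W_I$. Since $u(a(c))=0$, for dominant $u$ we have

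$$F_g(u)=\sum_{i\in I}u(\alpha_i)\,e_i(g).\tag{4.3}$$

**Lemma 4.3.** $L(c)$ is empty or connected.

*Proof.* Call $g\in c\cap\mathsf X$ *active* if the set $D(g)=\{i\in I:e_i(g)<0\}$ is nonempty. By (4.2), a member of $L(c)$ containing $g$ is contained in $G_{I\setminus i}\,g\in L(c)$ for some $i\in D(g)$. All the latter cosets contain $G_{I\setminus D(g)}\,g\in L(c)$. Thus each active $g$ determines one component of $L(c)$, and every component arises in this way.

For any $g\in c\cap\mathsf X$, let $N_g=\{u:F_g(u)<0\}$. This set is open and convex. If $u\in N_g$ and $wu$ is dominant, then $\tilde wg$ is active by (3.1) and (4.3). We claim that the component determined by $\tilde wg$ depends only on $g$.

First fix $u$, and suppose $wu=w'u=u_0$ is dominant. Put $J=\{i\in I:u_0(\alpha_i)=0\}$. Then $W_Jw=W_Jw'$. Factoring both through the shortest coset representative gives $G_J\tilde wg=G_J\tilde w'g$. By (4.3), $e_i(\tilde wg)<0$ for some $i\in I\setminus J$. The coset $G_{I\setminus i}\tilde wg\in L(c)$ then contains both $\tilde wg$ and $\tilde w'g$. So the component is a function of $u$.

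This function is constant on the intersection of $N_g$ with each of the finitely many closed Weyl chambers. As $N_g$ is connected, it is constant. Denote its value by $\kappa(g)$, defined whenever $N_g\ne\emptyset$. If $g$ is active, then $N_g$ contains a dominant functional, so $\kappa(g)$ is the component determined by $g$.

Now suppose that $N_g\ne\emptyset$ and that $g'=t_i^{-1}g\in\mathsf X$, with $i\in I$. Then $\mathrm{Hom}(S_i,A_g)=0$. By Lemma 3.2(2) and openness, there is $u\in N_g$ with $u(\alpha_i)>0$. By Lemma 3.2(1), $s_iu\in N_{g'}$. Choose $w$ with $wu$ dominant. Then $\ell(ws_i)>\ell(w)$, so $\widetilde{ws_i}\,g'=\tilde wg$. Hence $\kappa(g')$ is defined and equals $\kappa(g)$.

By Lemma 4.1, any two active elements reach a common element by such steps. They therefore determine the same component. ∎

**Proposition 4.4.** $L(c)$ is empty or contractible.

*Proof.* Use induction on $|I|$. Build $L(c)$ in the same order as above. The descending link of $c'=G_{I'}g$ inside $L(c)$ is $L(c')*U'$, where

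$$U'=\{J:I'\subsetneq J\subset I,\ h(G_Jg)\le h(c')\}.$$

The case $J=I$ does not occur here, because $h(c')<h(c)$.

By (4.1), $U'$ retracts onto $\{J:I'\subsetneq J\subset I\cap V_\ge(c')\}$, which is empty or has a greatest element. By induction, $L(c')$ is empty or contractible. So each step either adds an isolated point or preserves the homotopy type. Every component of $L(c)$ is therefore contractible, and Lemma 4.3 finishes the proof. ∎

## 5. Local minima

In this section we assume:

**(∗)** $E$ is symmetric, $\mathrm{Hom}^{<0}(E,E)=0$, and $\mathrm{End}(E)$ has no nonzero nilpotent element.

Fix $m\in\{1,2,\dots,\infty\}$ and put $\mathsf Y=\{g\in\mathsf X:gE\in\mathcal D^{\le m}\}$. For $m=\infty$ this is $\mathsf X$.

**Lemma 5.1.** Let $g\in\mathsf Y$, let $c=G_Ig$ be spherical, and let $u$ be a functional on $\mathbb R^I$. Then there are $g'\in c\cap\mathsf Y$ and a dominant $u'\in W_Iu$ with $F_{g'}(u')\le F_g(u)$.

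In particular, if $a(c)=0$, then $A_{g'}=0$ for some $g'\in c\cap\mathsf Y$.

*Proof.* Suppose $u(\alpha_i)<0$ for some $i\in I$. If $\mathrm{Hom}(S_i,A_g)=0$, replace $(g,u)$ by $(g,s_iu)$. Otherwise replace it by $(t_ig,s_iu)$. By Lemma 3.2, the value of $F$ does not increase. After finitely many steps $u$ is dominant.

In the second case we must check that $t_ig\in\mathsf Y$ when $m<\infty$. By (Sym), $S_i$ embeds in $A_g$. Also

$$\mathrm{Hom}(H^m(gE),A_g)=\mathrm{Hom}^{-m}(gE,gE)=0.$$

So $\mathrm{Hom}(H^m(gE),S_i)=0$, and Lemma 3.1(3) applies.

If $a(c)=0$, then $A_g\in\mathcal A_I$. Take $u$ negative on all $\alpha_i$ with $i\in I$. Then $F_g(u)=0$, and $u'$ is positive on these $\alpha_i$. This forces $A_{g'}=0$. ∎

**Proposition 5.2.** Let $c$ be a spherical coset meeting $\mathsf Y$, with $a(c)\ne0$ and $V_+(c)=\emptyset$. Suppose that no coset $c'\subset c$ meeting $\mathsf Y$ has smaller height. Then for some $g\in c\cap\mathsf Y$,

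$$gE\cong A_g\oplus\tau_{\ge1}(gE),\qquad A_g\perp\tau_{\ge1}(gE),\qquad A_g\ne0.$$

*Proof.* Put $a=a(c)$. Replace $c$ by a minimal subcoset that meets $\mathsf Y$ and has the same vector $a$. The hypotheses persist. Let $I$ be the index set of $c$.

**Step 1. For each $g\in c\cap\mathsf Y$, the vector $a$ is a convex combination, with all coefficients positive, of the dimension vectors of all large subobjects of $A_g$.**

We have $e_i(g)>0$ for all $i\in I$ and all $g\in c\cap\mathsf Y$. Indeed, if $e_i(g)<0$, then $G_{I\setminus i}\,g$ has smaller height. If $e_i(g)=0$, it has the same vector $a$, contradicting minimality.

By Lemma 5.1 and (4.3), $F_g(u)>0$ for every $u\ne0$. So $a$ lies in the interior, relative to $a+\mathbb R^I$, of the convex hull of the finitely many dimension vectors of large subobjects. This proves Step 1.

It also shows that each colour in $I$ occurs in the largest quotient of $A_g$ in $\mathcal A_I$. By (Sym), every simple with colour in $I$ is a composition factor of that quotient.

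For $g\in c\cap\mathsf Y$, let $j(g)$ be the greatest $n$ such that $H^n(gE)$ is not orthogonal to $A_g\oplus\bigoplus_{i\in I}S_i$. Since $A_g\ne0$, we have $j(g)\ge0$. Let $j$ be the minimum of $j(g)$ on $c\cap\mathsf Y$.

If $j=0$, the truncation triangle of a minimizing $gE$ splits and we are done. We assume $j\ge1$ and derive a contradiction.

**Step 2. If $j(g)=j$, $A=A_g$ and $B=H^j(gE)$, then $\mathrm{Hom}(B,A)=\mathrm{Hom}^1(B,A)=0$.**

Write $M=gE$, and let $\iota:A\to M$ be the natural map. Since $\tau_{>j}M\perp A$, we have $\mathrm{Hom}^n(M,A)=\mathrm{Hom}^n(\tau_{\le j}M,A)$ for all $n$.

For $n\le1-j$, the group $\mathrm{Hom}^{n-1}(\tau_{\le j}M,\tau_{\ge1}M)$ vanishes for degree reasons. So $\iota$ induces an injection on $\mathrm{Hom}^n(\tau_{\le j}M,A)$, and therefore an injection

$$\mathrm{Hom}^n(M,A)\hookrightarrow\mathrm{Hom}^n(M,M)\qquad(n\le1-j).$$

The triangle $\tau_{<j}M\to\tau_{\le j}M\to B[-j]$ gives

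$$\mathrm{Hom}(B,A)=\mathrm{Hom}^{-j}(M,A),\qquad\mathrm{Hom}^1(B,A)\hookrightarrow\mathrm{Hom}^{1-j}(M,A).$$

By (∗), the first group vanishes, and so does the second if $j\ge2$.

If $j=1$, a class in $\mathrm{Hom}^1(B,A)$ gives $\psi:M\to A$ with $\psi\iota=0$. Then $(\iota\psi)^2=0$, so $\iota\psi=0$ by (∗). Injectivity gives $\psi=0$.

**Step 3. We may choose $g$ so that also $\mathrm{Hom}(B,S_i)=0$ for all $i\in I$.**

Start with $g_0\in c\cap\mathsf Y$ satisfying $j(g_0)=j$, and put $R=\tau_{>j}(g_0E)$. Since $R\perp S_i$ for $i\in I$, the group $G_I$ fixes $R$. Inverse twists preserve $\mathcal D^{\le j}$, so

$$\tau_{>j}(\tilde w^{-1}g_0E)\cong R\qquad\text{for all }w\in W_I.\tag{5.1}$$

Choose $w\in W_I$ of greatest length with $g=\tilde w^{-1}g_0\in\mathsf X$. Then $g\in\mathsf Y$ by Lemma 3.1(1). The objects $A_g$ and $A_{g_0}$ are related by maps with kernels and cokernels in $\mathcal A_I$. So the cohomology objects of $R$ are orthogonal to $A_g$. Thus $j(g)\le j$, and equality holds by minimality.

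Let $i\in I$. If $\ell(ws_i)>\ell(w)$, then $t_i^{-1}g\notin\mathsf X$. By Lemma 3.1(2) and (Sym), $S_i$ embeds in $A_g$. Step 2 then gives $\mathrm{Hom}(B,S_i)=0$.

If $\ell(ws_i)<\ell(w)$, then (5.1) applies to both $g$ and $t_ig$. Hence

$$\mathrm{Hom}(B,S_i)=\mathrm{Hom}(gE,S_i[-j])=\mathrm{Hom}(t_igE,S_i[-j-1])=0.$$

**Step 4. The contradiction.**

Let $A'\subset A$ be large. By Step 3, $\mathrm{Hom}(B,A/A')=0$. With Step 2, this gives $\mathrm{Hom}(B,A')=\mathrm{Hom}^1(B,A')=0$. The same holds with $B$ replaced by $\Phi_xB\in\mathrm{add}\,B$. By (2.2),

$$(\underline{\dim}\,B,\underline{\dim}\,A')=\sum_xd_x\dim\mathrm{Hom}^2(\Phi_xB,A')\ge0.$$

On the other hand, $(\underline{\dim}\,B,a)\le0$, because $V_+(c)=\emptyset$. By Step 1, all these numbers vanish. Thus $B\perp A'$ for every large $A'$.

In particular $B\perp A$. Every simple with colour in $I$ is a quotient of one large subobject by another, so $B\perp S_i$ for all $i\in I$. This contradicts $j(g)=j$. ∎

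We also record the following observation.

**Lemma 5.3.** Suppose that $M,M'$ are symmetric, that $M\perp M'$, and that $M\oplus M'$ generates $\mathcal D$ as a thick subcategory. Then $M=0$ or $M'=0$.

*Proof.* Each simple of $\mathcal A$ lies in the thick subcategory generated by $M$ or in the one generated by $M'$. Both subcategories are stable under the $\Phi_x$, so simples of one colour lie on the same side. Adjacent colours are not orthogonal, by (H2). Since the Coxeter graph is connected, all simples lie on one side. ∎

## 6. The Deligne complex, faithfulness and classification

Put $\mathsf X_n=\{g:gS\in\mathcal D^{\ge-n}\}$ and $\mathcal P_n=\mathcal P(\mathsf X_n)$. These are the sets of §4 for $E=S[-n]$, which satisfies (∗). The posets $\mathcal P_n$ increase with $n$ and exhaust $\mathcal P$.

We have $G^+\subset\mathsf X_0$. Let $\mathcal P^+$ be the poset of spherical cosets meeting $G^+$.

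**Lemma 6.1.** $\mathcal P^+$ is a contractible connected component of $\mathcal P_0$, and is disjoint from $\mathcal P_{-1}$. If $g\in G^+$ and $gS\cong S$, then $g=1$.

*Proof.* For $g\in G^+$, let $R(g)=\{i:t_i^{-1}g\in\mathsf X_0\}$. This set is nonempty if $g\ne1$. It is empty if $gS\cong S$, by Lemma 3.1(2). This proves the last assertion.

We claim that $t_i^{-1}g\in G^+$ for all $i\in R(g)$, and use induction on the length of $g$. Write $g=t_jg'$ with $g'\in G^+$. We may assume $i\ne j$. For each reduced alternating word $w=s_js_i\cdots$, Lemma 3.3 gives $\tilde w^{-1}g\in\mathsf X_0$. The induction hypothesis, applied letter by letter, gives $\tilde w^{-1}g\in G^+$. Such words therefore have bounded length, so $m_{ij}<\infty$. Taking the longest one and using the braid relation gives $g\in t_iG^+$. This proves the claim.

By the claim and Lemma 3.3, $\tilde w^{-1}g\in G^+$ for all $w\in W_{R(g)}$. Hence $R(g)$ is spherical. As $W$ is infinite, $R(g)\ne V$, so $H^0(gS)\ne0$. Thus $G^+\cap\mathsf X_{-1}=\emptyset$.

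By the claim and Lemma 4.1, every $c\in\mathcal P^+$ satisfies $c\cap\mathsf X_0\subset G^+$. So $\mathcal P^+$ is a union of components of $\mathcal P_0$ and misses $\mathcal P_{-1}$.

Lemma 4.1 also shows that $c\cap G^+$ has a unique shortest element. An element $g\in G^+$ is the shortest one in $G_Ig$ exactly when $I\cap R(g)=\emptyset$.

The complex $\mathcal P^+$ is the union of the cones $\Delta_g=\{G_Ig:I\text{ spherical}\}$ for $g\in G^+$. Add these in order of nondecreasing length. For $g\ne1$, the cone $\Delta_g$ meets the union of the earlier ones in the poset of spherical $I$ with $I\cap R(g)\ne\emptyset$. That poset is contracted by $I\supset I\cap R(g)\subset R(g)$. Hence $\mathcal P^+$ is contractible. ∎

**Theorem 6.2.** The Deligne complex $\mathcal P$ is contractible. If $g\mathcal A=\mathcal A[n]$, then $g=1$ and $n=0$.

*Proof.* Let $K_n=\{g:gS\cong S[n]\}$. Nested hearts of bounded t‑structures are equal. So $g\in K_n$ if and only if $gS\in\mathcal A[n]$, and this holds if and only if $g\mathcal A=\mathcal A[n]$.

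For $z\in K_n$ we have $\mathsf X_n=\mathsf X_0z$ and $\mathsf X_{n-1}=\mathsf X_{-1}z$. By Lemma 6.1, the translates $\mathcal P^+z$ for $z\in K_n$ are distinct contractible components of $\mathcal P_n$, disjoint from $\mathcal P_{n-1}$. Let $\mathcal P_n'$ be the union of the other components. By Lemma 5.1, its height zero part is exactly $\mathcal P_{n-1}$.

Let $c\in\mathcal P_n'$ have positive height. If both $V_+(c)$ and $L(c)$ were empty, then Proposition 5.2 with $m=\infty$ and Lemma 5.3 would show that $c$ meets $K_n$. This is impossible for $c\in\mathcal P_n'$.

By Lemma 4.2 and Proposition 4.4, one of $U(c)$ and $L(c)$ is therefore contractible, and so is their join. Consequently $\mathcal P_{n-1}\hookrightarrow\mathcal P_n'$ is a homotopy equivalence.

Thus, up to homotopy, $\mathcal P_n$ is obtained from $\mathcal P_{n-1}$ by adding one isolated point for each element of $K_n$. Components never merge, and their homotopy types never change. But $\mathcal P=\bigcup_n\mathcal P_n$ is connected, and $1\in K_0$. Hence $\bigsqcup_nK_n=\{1\}$, and $\mathcal P\simeq\mathcal P^+$ is contractible. ∎

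**Theorem 6.3.** Suppose that $E\ne0$ satisfies (∗) and is not a direct sum of two nonzero orthogonal objects. Then $gE[n]\in\mathcal A$ for some $g\in G$ and $n\in\mathbb Z$.

*Proof.* Let $m$ be minimal such that some $gE[n]$ lies in $\mathcal D^{[0,m]}$, and replace $E$ by that object. Suppose $m\ge1$.

Choose a spherical coset $c$ of least height among those meeting $\mathsf Y$. By Lemma 4.2, $V_+(c)=\emptyset$. By Lemma 5.1 and the minimality of $m$, $a(c)\ne0$. Proposition 5.2 and the hypothesis on $E$ now give $g$ with $gE=A_g\in\mathcal A$. This contradicts the minimality of $m$. ∎

**Proof of Theorem B.** We are in the plain case.

(1) The action is free by Theorem 6.2. Let $\mathcal B$ be a finite length heart. Its simples form a basis of $K_0(\mathcal D)$, so there are finitely many. Their sum satisfies (∗), and by Lemma 5.3 it has no orthogonal splitting. Theorem 6.3 gives $g\mathcal B[n]\subset\mathcal A$, and hence equality.

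(2) By Theorem 6.3, we may assume that the spherical object $E$ lies in $\mathcal A$. Since $\chi(E,E)=2$, some $i$ has $\chi(S_i,E)>0$.

If both $\mathrm{Hom}(E,S_i)$ and $\mathrm{Hom}(S_i,E)$ are nonzero, then a composite $E\to S_i\to E$ is nonzero. It is therefore invertible, and $E\cong S_i$.

Otherwise Lemma 3.1 shows that $T_iE$ or $T_i^{-1}E$ lies in $\mathcal A$. Its dimension vector is $s_i\,\underline{\dim}\,E$, so it has smaller length. We conclude by induction. ∎

**Proof of Theorem C.** Both properties pass to finite products and are known in spherical type [De, BS]. So we may work in the setting of §2.1, with the category of §2.3.

Let $\mathcal M$ be the space of functionals $Z:\mathbb R^V\to\mathbb C$ such that $\mathrm{Im}\,Z$ lies in the interior of the Tits cone and $Z$ vanishes on no root $w\alpha_i$. By van der Lek's theorem, $\pi_1(\mathcal M/W)=G$. By Charney–Davis [CD, §1.5], the universal cover of $\mathcal M/W$ is homotopy equivalent to the Deligne complex. Both results hold for the linear reflection representations allowed in §2.1. Theorem 6.2 shows that $\mathcal M/W$ is aspherical, which is the K(π,1) conjecture.

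By Theorem 6.2, $g=1$ if and only if $gS\in\mathcal A$. This in turn holds if and only if

$$\mathrm{Hom}^{<0}(S,gS)=\mathrm{Hom}^{<0}(gS,S)=0.$$

The fusion categories in §2.3 have explicit Temperley–Lieb–Jones models over a number field. From a word for $g$, one computes the finite twisted complex $gS$ by successive cones. The displayed condition is then decided by linear algebra. ∎

## 7. Proof of Theorem A

The category $\mathcal D_Q$, with its vertex simples, is an instance of the plain case. Let $\mathcal I\subset\mathbb R^V$ be the closed convex cone spanned by the positive imaginary roots. Let $\mathcal R$ be the space of homomorphisms $Z:K_0(\mathcal D_Q)\to\mathbb C$ that vanish on no real root and nowhere on $\mathcal I\setminus\{0\}$. We use the following result.

**Covering theorem** ([Br] in affine type, [Ik] in general). The central charge induces a covering $\mathrm{Stab}^\circ(\mathcal D_Q)\to\mathcal R/W$, and $\pi_1(\mathcal R/W)\cong\mathbb Z\times G$. With suitable orientations, the generator of $\mathbb Z$ acts on the cover by $[2]$, and $t_i$ acts by $T_i$.

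**Proof of (2).** The fundamental group of $\mathrm{Stab}^\circ$ is the stabilizer in $\mathbb Z\times G$ of a point with heart $\mathcal A$. By Theorem 6.2 this stabilizer is trivial. So $\mathrm{Stab}^\circ$ is the universal cover of $\mathcal R/W$.

For $Z\in\mathcal R$, the image $Z(\mathcal I)$ is a closed sector of angle less than $\pi$. Its bisector defines a continuous $W$‑invariant map $\mathcal R\to S^1$ that commutes with rotation. Therefore $\mathcal R\cong S^1\times\mathcal F$, where $\mathcal F$ is the fibre over $\sqrt{-1}$.

The interior of the Tits cone consists of the functionals that are positive on $\mathcal I\setminus\{0\}$ [Kac, §5.8]. So rotation gives a deformation retraction of $\mathcal M$ onto $\mathcal F$. The space $\mathcal M$ is aspherical by Theorem 6.2 and [CD]. Hence $\mathcal R/W$ is aspherical, and the manifold $\mathrm{Stab}^\circ$ is contractible.

By Theorem B, an autoequivalence sends $\mathcal A$ to some $g\mathcal A[n]$. Twists and shifts preserve $\mathrm{Stab}^\circ$, so every autoequivalence does.

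**Proof of (1).** Let $Q$ be affine, with primitive imaginary root $\delta$. It remains to show that every locally finite stability condition $\sigma$ lies in $\mathrm{Stab}^\circ$. Let $Z$ be its central charge.

A $\sigma$‑stable object $E$ has only scalar endomorphisms and no negative self‑extensions, so $\chi(E,E)\le2$. The Euler form is positive definite on $K_0/\mathbb Z\delta$. The central charges of stable objects are therefore nonzero members of finitely many progressions $z+\mathbb Z\,Z(\delta)$.

Rotate $\sigma$ so that none of these countably many charges is real, and so that $Z(\delta)$ is either zero or nonreal. This does not change the component of $\sigma$. There is now $\varepsilon>0$ with $|\mathrm{Im}\,Z(E)|\ge\varepsilon$ for every stable $E$.

By local finiteness, every object of the heart of $\sigma$ is a finite extension of stable objects. Thus $\mathrm{Im}\,Z\ge\varepsilon$ on all nonzero objects of the heart, so the heart has finite length. By Theorem B it equals $g\mathcal A[n]$. Hence $\sigma\in\mathrm{Stab}^\circ$, and the whole stability space is contractible by (2). ∎
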